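\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[An inverse theorem for Wigner distributions]{A Sharp Inverse Theorem for Wigner Distributions and Quantum Unique Ergodicity without Hecke Symmetries}
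\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the Wigner distribution of a state is large on a set of vectors, then a positive proportion of these vectors have the commutation phases of a Gaussian system that does essentially as well. The bound is sharp, and the proportion depends neither on the dimension nor on the ground ring. As a result, we identify the exact obstruction to quantum unique ergodicity for every linear symplectomorphism of the $2d$-dimensional torus, along every sequence of Planck constants. For hyperbolic maps we obtain a zero--one law. For maps whose powers are all irreducible, unique ergodicity in position space implies unique ergodicity in phase space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Eigenvectors of small groups in the Weil representation}

Let $(V,\omega)$ be a symplectic vector space of dimension $2d$ over a finite field $\F_q$ of odd characteristic. A non-trivial additive character $\psi$ gives a Hilbert space $\cH$ carrying the Heisenberg representation $\pi$ and the Weil representation $\rho$ of $Sp(V)$. Given a commutative subgroup $T\subset Sp(V)$ and a unit character vector $\varphi$ of $T$, we are interested in the Wigner distribution
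\begin{equation}\label{Wigner}
\ip{\varphi}{\pi(v)\varphi},\qquad 0\neq v\in V.
\end{equation}

If $T$ is a maximal torus, then (\ref{Wigner}) is controlled by a complete exponential sum. Gurevich and Hadani \cite{GH1,GH2} bounded it sharply, using the self-reducibility of $\rho$. In quantum chaos, however, the natural group is the cyclic group generated by the dynamics. It can be as small as $\log q$, and for such groups exponential sums give no information.

In this paper we determine, for every $T$, when (\ref{Wigner}) can stay away from zero.

\subsection{Wigner distributions and commutation phases}

The function (\ref{Wigner}) is constant on the orbit $Tv$. Hence the question is which families of Heisenberg operators can all have a large expectation in one state.

We call a finite family $(W_n)_{n\in I}$ of unitary operators a \emph{Weyl system} with \emph{phases} $\theta_{nm}\in\R/2\pi\Z$ if
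\[
W_nW_m=e^{i\theta_{nm}}W_mW_n .
\]
Suppose for a moment that $W_n=e^{iX_n}$, where $[X_n,X_m]=-i\Theta_{nm}$ are scalars and the $X_n$ have mean zero and bounded variance in a state $\varphi$. Then
\[
\Theta_{nm}=-2\im\ip{X_n\varphi}{X_m\varphi},
\]
which is Robertson's form of the uncertainty principle \cite{Ro}. It says that $\Theta$ has a bounded \emph{factorization norm}
\[
\gamma(\Theta)=\min\Big\{\max_{n,m}|x_n||y_m|\ :\ \Theta_{nm}=x_n\cdot y_m\Big\},
\]
where $x_n,y_m$ are vectors in a Euclidean space of any dimension.

\begin{definition}
The \emph{width} of a subset $S\subset I$ is the minimum of $\gamma(\Theta)$ over all real skew-symmetric matrices $\Theta$ on $S$ with $\Theta_{nm}\equiv\theta_{nm}\pmod{2\pi}$. We call such a matrix a \emph{lift}. The width of a family of vectors $v_n\in V$ is that of the system $\pi(v_n)$.
\end{definition}

The sets of width zero are the isotropic ones. Phases of width $w$ are realized by a system of oscillators in whose Gaussian vacuum all the expectations are at least $e^{-w/4}$ (Subsection \ref{Fock}).

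For an arbitrary state Robertson's argument is not available. There are no operators $X_n$, the phases have no preferred lift, and a lower bound on $|\ip{\varphi}{W_n\varphi}|$ controls no variance.

\subsection{Sharp inverse theorem via coupling to an oscillator}

\subsubsection{\textbf{The inverse theorem}}

Our main result says that, up to passing to a positive proportion of the indices, no state does better than a Gaussian one.

\begin{theorem}[Inverse theorem]\label{inverse}
For $0<\delta_0<\delta\le1$ there is $c=c(\delta,\delta_0)>0$ with the following property. Let $(W_n)_{n\in I}$ be a Weyl system, and let $\varphi$ be a unit vector with $|\ip{\varphi}{W_n\varphi}|\ge\delta$ for all $n$. Then there is $S\subset I$, with $|S|\ge c|I|$, whose width $w$ satisfies
\[
e^{-w/4}\ge\delta_0 .
\]
\end{theorem}

The statement is false for every $\delta_0>\delta$ (Proposition \ref{optimal}). Together with a converse construction it answers the question above.

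\begin{theorem}[Wigner distributions for arbitrary groups]\label{groups}
Let $T\subset Sp(V)$ be a commutative subgroup, $v\in V$, and $0<\delta_0<\delta$.
\begin{enumerate}
\item If a unit character vector of $T$ has $|\ip{\varphi}{\pi(v)\varphi}|\ge\delta$, then a proportion $c(\delta,\delta_0)$ of the orbit $Tv$ has width at most $4\log(1/\delta_0)$.
\item If a proportion $c$ of $Tv$ has width at most $w$, then some unit character vector of $T$ has $|\ip{\varphi}{\pi(2v)\varphi}|\ge ce^{-w}$.
\end{enumerate}
\end{theorem}

The constants do not depend on $q$, $d$, $T$ or $v$.

\subsubsection{\textbf{Earlier work}}

Uncertainty relations for two Weyl operators are known; see for instance \cite{RTW}. For many operators the standard tool is that a long family of pairwise nearly anticommuting unitaries cannot all have large expectations. It was applied to cat maps by Narnhofer and Thirring \cite{NT}. This excludes configurations of bounded size, but it does not describe the systems that remain.

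For phases in $\{0,\pi\}$, King, Gosset, Kothari and Babbush \cite{KGKB} conjectured a strong bound for covering the operators with large expectation by commuting subsets. Their bound was refuted in \cite{SLH}. We know of no earlier structure theorem for general phases.

\subsubsection{\textbf{The method}}

We maximize a very convex function of the expectations. The maximum is taken over all states, and also over all changes of the phases obtained by coupling the system to oscillators. Each coupling is charged a penalty. We then prove that the maximizing system is \emph{exactly} commutative, so the oscillators have absorbed all the phases.

Cancelling commutators with an auxiliary system is an idea of Arthurs and Kelly \cite{AK}. Showing that the optimizer of a penalized functional is exactly structured is the strategy of \cite{GGMT}. Our use of a double commutator is of the kind familiar from infrared bounds \cite{DLS}.

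\subsection{Quantum chaos problem}

\subsubsection{\textbf{The Hannay--Berry model}}

The model \cite{HB} attaches to $\hbar=1/N$ a Hilbert space $\cH_N$ of dimension $N^d$. It quantizes each character $\xi\in\Lambda=\Z^{2d}$ of the torus by an operator $\pi(\xi)$, and each $A\in Sp(2d,\Z)$ by a unitary operator $\rho(A)$.

Let $\cN$ be an infinite set of positive integers. We say that \emph{quantum unique ergodicity (QUE) holds for $A$ along $\cN$} if
\[
\ip{\varphi_N}{\pi(\xi)\varphi_N}\to0\qquad(N\in\cN,\ N\to\infty)
\]
for every $\xi\neq0$ and every choice of unit eigenvectors $\varphi_N$ of $\rho(A)$.

For Hecke eigenvectors equidistribution is well understood \cite{KR1,GH1,GH2,Ke}. For arbitrary eigenvectors QUE can fail. Faure, Nonnenmacher and De Bi\`evre \cite{FND} found counterexamples when the period of $A$ modulo $N$ is of order $\log N$. Kelmer \cite{Ke} found counterexamples when $A$ preserves a rational isotropic subspace.

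In the other direction, under suitable hypotheses on $A$, QUE holds along sets of density one \cite{KR2,Bo,KORS} and along powers of a fixed prime \cite{BS}. These results rest on long periods. There are also constraints on the limit measures that hold for all $N$ \cite{FN,DJ}.

\subsubsection{\textbf{Quantum unique ergodicity without Hecke symmetries}}

Let $P=P(N)$ be the order of $A$ modulo $2N$.

\begin{definition}
A non-zero $\xi\in\Lambda$ is \emph{coherent} along an infinite set $\cN$ if there are $c,C>0$ with the following property. For every $N\in\cN$ there is $S\subset\Z/P\Z$, with $|S|\ge cP$, such that the system $(\pi(A^n\xi))_{n\in S}$ has width at most $C$.
\end{definition}

This is a condition on the residues $\omega(A^n\xi,\xi)$ modulo $N$ alone. In Kelmer's examples the whole orbit has width zero. In the examples of \cite{FND} a time interval of length comparable to $\log N$ has small width. The next theorem shows that coherence accounts for every failure of QUE.

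\begin{theorem}[The obstruction to QUE]\label{QUE}
For every $A\in Sp(2d,\Z)$ and every $\cN$ the following are equivalent.
\begin{enumerate}
\item QUE holds for $A$ along $\cN$.
\item Every state equidistributes at almost all times. That is, for $\xi\ne0$,
\[
\max_{|\varphi|=1}\ \frac1P\sum_{n=1}^P\big|\ip{\rho(A)^n\varphi}{\pi(\xi)\rho(A)^n\varphi}\big|^2\to0\qquad(N\in\cN).
\]
\item No character is coherent along an infinite subset of $\cN$.
\end{enumerate}
\end{theorem}

If $A$ is hyperbolic, then any failure of QUE, however small, forces nearly perfect revivals. Denote by $M_N(\xi)$ the $P\times P$ matrix whose $(n,m)$ entry is $\omega(A^n\xi,A^m\xi)/N$ reduced modulo $1$ to $(-\frac12,\frac12]$.

\begin{theorem}[Zero--one law]\label{zeroone}
Assume that $A$ has no eigenvalue of modulus one. The following are equivalent.
\begin{enumerate}
\item QUE fails for $A$ along $\cN$.
\item There is $\xi\ne0$ with the following property. For every $\varepsilon>0$ there is $c>0$ such that, for infinitely many $N\in\cN$, some unit vector $\varphi\in\cH_N$ satisfies
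\[
\re\ip{\rho(A)^n\varphi}{\pi(\xi)\rho(A)^n\varphi}\ge1-\varepsilon
\]
for a proportion $c$ of all times $n$.
\item There is $\xi\neq0$ with the following property. For every $\varepsilon>0$ there is $c>0$ such that, for infinitely many $N\in\cN$, the matrix $M_N(\xi)$ has a principal submatrix $M$ of size at least $cP$ with
\[
\gamma(M)\le\varepsilon,\qquad\operatorname{rank}M\le\varepsilon\log N .
\]
\end{enumerate}
\end{theorem}

\subsubsection{\textbf{Position space and phase space}}

Han \cite{Han} recently proved that, on a surface with ergodic geodesic flow, eigenfunctions that equidistribute in position space equidistribute in phase space. His proof shows that an invariant measure with uniform projection is uniform. He also shows that this classical statement is false for every hyperbolic automorphism of the two-torus. At the level of QUE the implication holds nevertheless, and in all dimensions.

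\begin{theorem}[Position space suffices]\label{position}
Assume that every positive power of $A$ has an irreducible characteristic polynomial over $\Q$. If QUE fails along $\cN$, then for every $\eta\neq0$ it fails for some non-zero multiple of the character $\eta$.

In particular, QUE holds along $\cN$ if and only if all eigenvectors equidistribute in position space.
\end{theorem}

The hypothesis holds for every hyperbolic $A\in SL(2,\Z)$. The eigenvectors that fail in position space need not be those that were known to fail in phase space.

\begin{theorem}[Commensurability]\label{commens}
Let $A,B\in Sp(2d,\Z)$ have positive powers that are conjugate in $GSp(2d,\Q)$. Let $r>0$ be a rational number with $r\cN\subset\Z$. Then QUE holds for $A$ along $\cN$ if and only if it holds for $B$ along $r\cN$.

In particular, for hyperbolic $A\in SL(2,\Z)$, the validity of QUE along $\cN$ depends only on the real quadratic field generated by the eigenvalues.
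\end{theorem}

\begin{remark}
We do not decide whether a generic $A$ with $d\ge2$ satisfies QUE along all integers. For hyperbolic $A$, Theorem \ref{zeroone} turns this into a Diophantine question about the matrices $M_N(\xi)$, which we leave open.
\end{remark}

\subsection{Results}

\begin{enumerate}
\item \emph{Inverse theorem.} The main result is Theorem \ref{inverse}. It applies to all Heisenberg groups, whether real, $p$-adic or finite.
\item \emph{Theta states.} Conversely, each set of bounded width gives a state of the finite Heisenberg representation with a large and non-negative Wigner distribution.
\item \emph{Quantum unique ergodicity.} We obtain Theorems \ref{QUE}--\ref{commens}, with no assumption on $N$, on the period, or on Hecke symmetries.
\end{enumerate}

\subsection{Structure of the paper}

Section \ref{sWeyl} contains preliminaries on the factorization norm and on oscillators. Section \ref{sInverse} is the main technical part, where we prove the inverse theorem. Section \ref{sWigner} constructs the theta states. Section \ref{sHB} recalls the Hannay--Berry model, and Section \ref{sQUE} treats quantum unique ergodicity. Appendices \ref{proofs} and \ref{Prigid} supply the proofs postponed from Section \ref{sInverse}.

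\section{Weyl systems}\label{sWeyl}

Inner products $\ip{\cdot}{\cdot}$ are linear in the second variable. We write $x_+=\max(x,0)$.

\subsection{The factorization norm}

The function $\gamma$ is a norm. It bounds every entry and is invariant under transposition. It does not increase when rows or columns are deleted or repeated. For a $k\times k$ matrix $M$ we have
\begin{equation}\label{hadamard}
|\det M|\le\gamma(M)^k,\qquad\|M\|_{\mathrm{tr}}\le k\,\gamma(M).
\end{equation}
Both bounds follow from the factorization, by the Hadamard and Cauchy--Schwarz inequalities.

\begin{lemma}\label{gram}
A real skew-symmetric matrix $\Theta$ has $\gamma(\Theta)\le w$ if and only if $\Theta_{nm}=\im\ip{z_n}{z_m}$ for some complex vectors with $|z_n|^2\le w$.
\end{lemma}

Indeed, $\im\ip{z}{z'}$ is the real inner product of $iz$ and $z'$. Conversely, if $\Theta_{nm}=x_n\cdot y_m$ with $|x_n|^2,|y_m|^2\le w$, take $z_n=(x_n+iy_n)/\sqrt2$.

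\subsection{The Fock representation}\label{Fock}

For $z\in\C^k$ let $D(z)$ be the displacement operator on the Fock space, and let $e_0$ be the vacuum. Then
\begin{equation}\label{fock}
D(z)D(z')=e^{-i\im\ip z{z'}}D(z+z'),\qquad\ip{e_0}{D(z)e_0}=e^{-|z|^2/2}.
\end{equation}
Thus $(D(z_n))$ is a Weyl system with phases $-2\im\ip{z_n}{z_m}$. By Lemma \ref{gram}, phases of width $w$ are realized in this way with vacuum expectations at least $e^{-w/4}$.

If $k=1$ and $e_1$ is the first excited state, then
\begin{equation}\label{fock1}
\ip{e_1}{D(z)e_0}=ze^{-|z|^2/2},\qquad\ip{e_0}{D(z)e_1}=-\bar ze^{-|z|^2/2},
\end{equation}
and $\ip{e_1}{D(z)e_1}=1+O(|z|^2)$.

\section{The inverse theorem}\label{sInverse}

In this section $(W_n)_{n\in I}$ is a Weyl system with phases $\theta_{nm}$, whose expectations in some unit vector all have modulus at least $\delta$. We fix $0<\beta<\delta$, $0<\alpha<\frac12$ and an integer $\ell\ge2$. We put $K=1/\beta$.

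\subsection{Extremal configurations}

\begin{definition}
A \emph{configuration} consists of a subset $S\subset I$, complex vectors $(z_n)_{n\in S}$, a Weyl system $(W'_n)_{n\in S}$ with phases
\[
\theta'_{nm}=\theta_{nm}-2\im\ip{z_n}{z_m}
\]
on some Hilbert space, and a unit vector $\varphi$ in that space. Its \emph{value} is
\[
\sum_{n\in S}(u_n-\beta)_+^\ell,\qquad\text{where } u_n=|\ip{\varphi}{W'_n\varphi}|\,e^{-\alpha|z_n|^2}.
\]
It is \emph{uncoupled} if all $z_n=0$.
\end{definition}

\begin{lemma}\label{exists}
There is a configuration of maximal value with $u_n>\beta$ for all $n\in S$, and it has $|S|\ge(\delta-\beta)^\ell|I|$. The same holds in the class of uncoupled configurations.
\end{lemma}

For a proof see Appendix \ref{Pexists}.

Take a maximal configuration as in the lemma, in either class, and write $\av Y=\ip\varphi{Y\varphi}$. Define
\[
V_n=\frac{W'_n}{\av{W'_n}}=1+c_n+is_n,\qquad w_n=u_n(u_n-\beta)^{\ell-1},\qquad L=-\sum_{n\in S}w_nc_n,
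\]
with $c_n,s_n$ self-adjoint. Then $\av{c_n}=\av{s_n}=0$, $\|V_n\|\le K$ and $w_n>0$.

\begin{proposition}[Variational inequalities]\label{variation}
We have $L\ge0$ and $L\varphi=0$. For every unit vector $\varphi'$ and every vector $\phi$,
\begin{align}
\sum_nw_n\big(|\ip{\varphi'}{V_n\varphi'}|-1\big)_+^2&\le\frac2{\ell-1}\ip{\varphi'}{L\varphi'},\label{M}\\
\sum_nw_n|\ip\phi{c_n\varphi}|^2&\le\frac2{\ell-1}\ip\phi{L\phi}.\label{Cineq}
\end{align}
If the configuration is maximal among all configurations, then also
\begin{equation}\label{Sineq}
\sum_nw_n|\ip\phi{s_n\varphi}|^2\le(\tfrac12+\alpha)\ip\phi{L\phi}.
\end{equation}
\end{proposition}

For a proof see Appendix \ref{Pvariation}.

\subsection{A particular case}

Assume first that all phases lie in $\{0,\pi\}$. Take a maximal uncoupled configuration with $\ell>4K^2+1$. We claim that its operators commute.

Fix $m\in S$, and let $a$ be the total weight $\sum w_n$ of the $n$ with $\theta_{nm}=\pi$. For these $n$ the operator $1+c_n$ anticommutes with $V_m$, so
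\[
\ip{c_n\varphi}{V_m\varphi}+\ip{V_m^*\varphi}{c_n\varphi}=-2 .
\]
Conjugation by $V_m$ or $V_m^*$ adds to $L$ the sum of $2w_n(1+c_n)$ over these $n$. Hence $\ip\phi{L\phi}\le2K^2a$ for $\phi=V_m\varphi$ and for $\phi=V_m^*\varphi$. Adding the two instances of (\ref{Cineq}) gives $2a\le8K^2a/(\ell-1)$. Therefore $a=0$, as claimed.

\begin{corollary}\label{integer}
An integer skew-symmetric matrix $Z$ with $\gamma(Z)\le C$ vanishes on a principal submatrix that contains a proportion $c(C)>0$ of the indices.
\end{corollary}

To see this, apply the claim to the Fock system with commutators $(-1)^{Z_{nm}}$. It shows that $Z$ is even on a positive proportion of the indices. Replace $Z$ there by $Z/2$, and repeat until $\gamma(Z)<1$.

Corollary \ref{integer} is a version for principal submatrices of a theorem of Balla, Hambardzumyan and Tomon \cite{BHT} on large constant submatrices.

\subsection{The general case}

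For general phases (\ref{Cineq}) is not enough. In the harmonic approximation $L$ is the Hamiltonian of a system of oscillators, and the two sides of (\ref{Sineq}), without the factor $\frac12+\alpha$, agree on one-particle states. So a constant smaller than $1$ should leave no room for any oscillator. The next theorem proves this without any approximation.

\begin{theorem}[Rigidity]\label{rigid}
There is $\ell_0=\ell_0(K,\alpha)$ such that, for $\ell\ge\ell_0$, the inequalities \emph{(\ref{M})}, \emph{(\ref{Cineq})} and \emph{(\ref{Sineq})} imply that the operators $V_n$ commute.
\end{theorem}

For a proof see Appendix \ref{Prigid}.

\subsubsection{Proof of Theorem \ref{inverse}}

Choose $\beta\in(\delta_0,\delta)$. Then choose $\alpha<\frac12$ with $\beta^{1/(2\alpha)}\ge\delta_0$, and take $\ell=\ell_0(K,\alpha)$.

A maximal configuration has $|S|\ge(\delta-\beta)^\ell|I|$. By Theorem \ref{rigid}, $\theta_{nm}\equiv2\im\ip{z_n}{z_m}$ on $S$. Since $u_n>\beta$, we have $|z_n|^2<\alpha^{-1}\log(1/\beta)$. By Lemma \ref{gram} the width of $S$ is at most
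\[
2\alpha^{-1}\log(1/\beta)\le4\log(1/\delta_0).
\]
This completes the proof.

\begin{proposition}[Sharpness]\label{optimal}
For $0<\delta<\delta_0\le1$ the conclusion of Theorem \ref{inverse} fails for every $c>0$.
\end{proposition}

For a proof see Appendix \ref{Poptimal}.

\section{Wigner distributions for arbitrary groups}\label{sWigner}

Let $V$ be a finite abelian group with an alternating bicharacter $b$. By a \emph{Heisenberg representation} we mean a family of unitary operators $\pi(v)$ on a finite-dimensional space $\cH$ such that
\[
\pi(v)\pi(v')=b(v,v')\pi(v+v'),
\]
and such that each $\pi(v)$ either is the identity or has trace zero. Over $\F_q$ we take $b=\psi(\frac12\omega)$.

\subsection{Theta states}

\begin{proposition}\label{theta}
Let $(v_n)_{n\in S}$ have width at most $w$. There is a density operator $R$ on $\cH$ such that
\[
\Tr(R\,\pi(2v))\ge0\quad(v\in V),\qquad\Tr(R\,\pi(2v_n))\ge e^{-w}\quad(n\in S).
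\]
\end{proposition}

\begin{proof}
Let $\Theta$ be a lift with $\gamma(\Theta)\le w$, so that $b(v_n,v_m)^2=e^{i\Theta_{nm}}$. Choose $z_n$ with $\im\ip{z_n}{z_m}=2\Theta_{nm}$ and $|z_n|^2\le2w$. For $k\in\Z^S$ put
\[
v(k)=\sum k_nv_n,\qquad z(k)=\sum k_nz_n .
\]
By (\ref{fock}), the cocycles of $\pi(2v(k))$ and $D(z(k))$ are inverse to each other. Hence their tensor product is a unitary representation of $\Z^S$.

For $\varepsilon>0$ the function $e^{-\varepsilon|k|^2}$ has a strictly positive Fourier transform. Its sum against this representation is therefore a positive invertible operator. Compressing to the vacuum, we get
\[
R_\varepsilon=\sum_{k\in\Z^S}g(k)\,\pi(2v(k))>0,\qquad g(k)=e^{-|z(k)|^2/2-\varepsilon|k|^2}.
\]

Suppose $\pi(2v(k)+2v)$ is the identity. Then it commutes with $\pi(v(k))$, and so $b(2v(k),2v)=b(v(k),2v(k)+2v)^2=1$. Therefore
\[
\Tr(R_\varepsilon\pi(2v))=\dim\cH\sum_{k:\ \pi(2v(k)+2v)=1}g(k)\ \ge0 .
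\]

For $v=0$ the sum runs over a subgroup $\mathcal L\subset\Z^S$. For $v=v_n$ it runs over $\mathcal L-\mathbf e_n$, where $\mathbf e_n$ is the $n$-th basis vector. We now use a standard inequality for Gaussian lattice sums (cf.\ \cite{Ba}). Since $g$ is a Gaussian,
\[
g(k-\mathbf e_n)+g(-k-\mathbf e_n)\ge2g(k)g(\mathbf e_n).
\]
Summing over $k\in\mathcal L$ gives $\Tr(R_\varepsilon\pi(2v_n))\ge e^{-w-\varepsilon}\Tr R_\varepsilon$. Take for $R$ a limit point of $R_\varepsilon/\Tr R_\varepsilon$ as $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{groups}}\label{Pgroups}

The proof works for any Heisenberg representation and any finite commutative group $T$ acting on $V$ by automorphisms, with a unitary representation $\rho$ such that $\rho(g)\pi(v)\rho(g)^{-1}=\pi(gv)$.

The Wigner distribution of a character vector is constant on $Tv$. So (1) follows from Theorem \ref{inverse}.

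For (2), take $R$ from Proposition \ref{theta}, and let $\overline R$ be the average of $\rho(g)^{-1}R\rho(g)$ over $T$. Then $\Tr(\overline R\,\pi(2v))$ is the average of $\Tr(R\,\pi(2v'))$ over $v'\in Tv$, which is at least $ce^{-w}$. The operator $\overline R$ commutes with $T$, so it is a convex combination of projectors on character vectors. One of these vectors satisfies the required bound.

\section{The Hannay--Berry model}\label{sHB}

\subsection{The phase space}

The characters of the $2d$-dimensional torus form the lattice $\Lambda=\Z^d\times\Z^d$. It carries the form $\omega((a,b),(a',b'))=a\cdot b'-a'\cdot b$. We regard $A\in Sp(2d,\Z)$ as an automorphism of $(\Lambda,\omega)$.

\subsection{Quantization}

Let $N\ge1$ and $\kappa=-e^{\pi i/N}$. On $\cH_N=L^2((\Z/N\Z)^d)$ define
\[
\pi(a,b)f(x)=\kappa^{2a\cdot x-a\cdot b}f(x-b).
\]
Then $\pi(\xi)\pi(\eta)=\kappa^{\omega(\xi,\eta)}\pi(\xi+\eta)$. The operator $\pi(\xi)$ is the identity for $\xi\in N\Lambda$ and has trace zero otherwise. So $\pi$ is a Heisenberg representation of $\Lambda/2N\Lambda$, with commutation phases $2\pi\omega(\xi,\eta)/N$.

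The operator $\pi(a,0)$ is multiplication by $e^{2\pi ia\cdot x/N}$. Equidistribution in position space means that its expectations tend to zero for every $a\ne0$.

\subsection{The quantum dynamical system}

The projective representations $\pi$ and $\pi\circ A$ are irreducible, and have the same cocycle and the same character. Hence there is a unitary operator $\rho(A)$, unique up to a scalar, with
\[
\rho(A)\pi(\xi)\rho(A)^{-1}=\pi(A\xi).
\]
We normalize it by $\rho(A)^P=1$, so that Subsection \ref{Pgroups} applies with $T=\Z/P\Z$.

For odd primes $N$ this is the model of \cite{GH1}. For $A\equiv I\pmod 2$, the convention of \cite{KORS} differs from ours only by signs of the $\pi(\xi)$, which do not affect QUE.

\section{Quantum unique ergodicity}\label{sQUE}

\subsection{The general case}

\subsubsection{Proof of Theorem \ref{QUE}}

Clearly (2) implies (1).

If (3) fails, then Theorem \ref{groups}(2) gives eigenvectors whose Wigner distribution at $2\xi$ stays away from zero. So (1) fails.

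If (2) fails, then for some $\xi\ne0$ and $\delta>0$ the average in (2) is at least $2\delta^2$ for infinitely many $N$. For these $N$ there is a unit vector with $|\ip\varphi{\pi(A^n\xi)\varphi}|\ge\delta$ for at least $\delta^2P$ values of $n$. By Theorem \ref{inverse}, $\xi$ is coherent along these $N$, so (3) fails.

\subsubsection{Proof of Theorem \ref{commens}}

In the definition of coherence one may replace $P$ by any multiple of it. One may also translate $S$, since the phases depend only on $n-m$.

Let $gA^a=B^bg$, where $a,b\ge1$ and $g$ is an integer matrix that multiplies $\omega$ by $\mu\ne0$. Choose $q\ge1$ such that $k=q^2\mu/r$ is an integer. For $\xi\ne0$ put $\eta=qg\xi$. Then
\[
\frac{\omega(B^{bn}\eta,B^{bm}\eta)}{rN}=k\,\frac{\omega(A^{an}\xi,A^{am}\xi)}N .
\]

Suppose that $\xi$ is coherent for $A$ along some infinite $\cN'\subset\cN$, with constants $c,C$. After translating $S$, the set $S_0=\{n:an\in S\}$ has density at least $c$. Multiplying a lift by $k$, we see that the times $bS_0$ have width at most $|k|C$ for $B$ and $\eta$ at level $rN$. They have density at least $c/b$. So $\eta$ is coherent for $B$ along $r\cN'$.

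The hypotheses are symmetric in $A$ and $B$, so Theorem \ref{QUE} completes the proof.

\subsection{The irreducible case}

We use Szemer\'edi's theorem \cite{Sz} in the following form.

\begin{lemma}\label{AP}
Given $c>0$ and $d,k_0\ge1$, there are $c_1>0$ and $k_1$ with the following property. If $S\subset\Z/P\Z$ has density at least $c$, then for some $k\in[k_0,k_1]$ the set
\[
S_k=\{n:\ n+jk\in S\text{ for all }|j|\le d\}
\]
has density at least $c_1$.
\end{lemma}

\begin{proof}
Choose $J$ such that every subset of $\{1,\dots,J\}$ of density at least $c/2$ contains an arithmetic progression of length $2d+1$. For a proportion at least $c/2$ of the $x\in\Z/P\Z$, the set $\{1\le j\le J:x+jk_0\in S\}$ has density at least $c/2$. There are at most $J^2$ progressions, so one of them occurs for a proportion at least $c/(2J^2)$ of all $x$.
\end{proof}

\subsubsection{Proof of Theorem \ref{position}}

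By Theorem \ref{QUE}, some $\xi$ is coherent along an infinite subset of $\cN$. Let $S$ and $\Theta$ be the corresponding sets and lifts, with $\gamma(\Theta)\le C$. Apply Lemma \ref{AP}, and pass to a subsequence on which $k$ is constant.

Since $A^k$ acts irreducibly on $\Lambda\otimes\Q$, there are integers $q\ne0$ and $a_j$ with
\[
q\eta=\sum_{|j|\le d}a_jA^{jk}\xi .
\]
The matrix $\sum_{j,j'}a_ja_{j'}\Theta_{n+jk,\,m+j'k}$, for $n,m\in S_k$, is a lift for the vectors $A^nq\eta$. Its factorization norm is at most $C(\sum|a_j|)^2$. So $q\eta$ is coherent, and by Theorem \ref{groups}(2), QUE fails for the character $2q\eta$.

Taking $\eta=(a,0)$ gives the last assertion.

\subsection{The hyperbolic case}

\subsubsection{Proof of Theorem \ref{zeroone}}

By Theorem \ref{QUE}, (2) implies (1). We show that (1) implies (3) in three steps, and then that (3) implies (2).

Assume (1). Some $\xi$ is coherent along an infinite subset of $\cN$. Let $S$ be the corresponding set of times. Dividing a lift by $2\pi$, we get a skew-symmetric matrix $X$ on $S$ with
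\[
X_{nm}\equiv\omega(A^n\xi,A^m\xi)/N\pmod1,\qquad\gamma(X)\le C .
\]
Fix $0<\varepsilon_1<\frac12$.

\textbf{Step 1.} \emph{A relation with a dominant coefficient.} Let $\lambda_1^{\pm1},\dots,\lambda_d^{\pm1}$ be the eigenvalues of $A$, with $|\lambda_i|>1$. Write
\[
x^{-d}\det(x-A^k)=\prod_{i=1}^d(x+x^{-1}-\lambda_i^k-\lambda_i^{-k})=\sum_{|j|\le d}a_jx^j .
\]
The $a_j$ are integers and $\sum a_jA^{jk}=0$. After division by $\prod(-\lambda_i^k)$, this Laurent polynomial tends to $1$ as $k\to\infty$. Hence there is $k_0$ such that
\[
C\sum_{j\ne0}|a_j|\le\varepsilon_1|a_0|\qquad\text{for all }k\ge k_0 .
\]
Take $k\in[k_0,k_1]$ and $S_k$ from Lemma \ref{AP}.

\textbf{Step 2.} \emph{Removing the integer part.} For $n,m\in S_k$ put
\[
Z_{nm}=\sum_{|j|\le d}a_j\,(X_{n+jk,\,m}+X_{n,\,m+jk}).
\]
This matrix is skew-symmetric. It is integral because $\sum a_jA^{jk}=0$. Its factorization norm is bounded independently of $N$. By Corollary \ref{integer} it vanishes on a set $S'\subset S_k$ with $|S'|\ge c'P$, where $c'>0$ does not depend on $N$. On $S'$ we have
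\[
X_{nm}=-\frac1{2a_0}\sum_{j\ne0}a_j\,(X_{n+jk,\,m}+X_{n,\,m+jk}).
\]
So the restriction $M$ of $X$ to $S'$ has $\gamma(M)\le\varepsilon_1$. Its entries lie in $(-\frac12,\frac12)$, and therefore it is a principal submatrix of $M_N(\xi)$.

\textbf{Step 3.} \emph{The rank.} The matrix $M$ is the sum of an integer matrix and $1/N$ times an integer matrix of rank at most $2d$. By multilinearity in the rows, all its minors lie in $N^{-2d}\Z$. By (\ref{hadamard}), a non-zero minor of size $h$ forces $N^{-2d}\le\varepsilon_1^h$. Hence
\[
\operatorname{rank}M\le\frac{2d\log N}{\log(1/\varepsilon_1)} .
\]
Taking $\varepsilon_1$ small proves (3).

\textbf{Step 4.} \emph{Revivals.} Assume (3), and let $M$ be a principal submatrix on a set $S'$ with $\gamma(M)\le\varepsilon_1<\frac12$. Then $M$ is skew-symmetric and $2\pi M$ is a lift. By Proposition \ref{theta}, there is a unit vector $\varphi$ for which the average of $\re\ip\varphi{\pi(2A^n\xi)\varphi}$ over $n\in S'$ is at least $1-2\pi\varepsilon_1$. So at least half of these numbers are at least $1-4\pi\varepsilon_1$. This is (2) for the character $2\xi$, at the times $-n$.

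This completes the proof of Theorem \ref{zeroone}.

\appendix

\section{Proofs}\label{proofs}

\subsection{Proof of Lemma \ref{exists}}\label{Pexists}

Take a maximizing sequence of configurations, and delete the indices with $u_n\le\beta$. This does not change the values, and it makes the $|z_n|$ bounded.

Pass to a subsequence along which $S$ is constant and the Gram matrices of the $z_n$ converge. Each configuration defines a positive definite function on the free group generated by $S$, namely the expectation of a word in the $W'_n$. We may assume that these functions converge pointwise.

The commutation relations are linear identities between values of these functions, so they pass to the limit. The Gelfand--Naimark--Segal construction then gives a configuration of maximal value. Delete again the indices with $u_n\le\beta$.

The original system has value at least $(\delta-\beta)^\ell|I|$, and every value is at most $|S|$. This gives the lower bound on $|S|$. The uncoupled case is identical.

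\subsection{Proof of Proposition \ref{variation}}\label{Pvariation}

Suppose that a competing configuration on $S$ replaces each $u_n$ by $u_nx_n$. By convexity for $x_n\le1$, and by the binomial theorem for $x_n\ge1$,
\[
(u_nx_n-\beta)_+^\ell\ge(u_n-\beta)^\ell+\ell w_n(x_n-1)+\binom\ell2w_n(x_n-1)_+^2 .
\]
Maximality therefore gives
\begin{equation}\label{master}
\sum_nw_n\Big(x_n-1+\frac{\ell-1}2(x_n-1)_+^2\Big)\le0 .
\end{equation}

\subsubsection{Changing the vector}

Replace $\varphi$ by a unit vector $\varphi'$. Then
\[
x_n=|\ip{\varphi'}{V_n\varphi'}|\ge1+\ip{\varphi'}{c_n\varphi'},
\]
and (\ref{master}) gives (\ref{M}). In particular $L\ge0$. Since $\av L=0$, we get $L\varphi=0$.

It follows that (\ref{Cineq}) and (\ref{Sineq}) do not change when a multiple of $\varphi$ is added to $\phi$. So we assume $\phi\perp\varphi$.

Let $\varphi'$ be the normalization of $\varphi+t\phi$. Then $x_n=1+2t\re\ip\phi{c_n\varphi}+O(t^2)$. Letting $t\to0^+$ in (\ref{M}) gives
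\[
4\sum_nw_n\big(\re\ip\phi{c_n\varphi}\big)_+^2\le\frac2{\ell-1}\ip\phi{L\phi}.
\]
Adding this for $\pm\phi$ and $\pm i\phi$ gives (\ref{Cineq}).

\subsubsection{Coupling to an oscillator}

Let $\zeta_n\in\C$. Replace $z_n$ by $z_n\oplus t\zeta_n$ and $W'_n$ by $W'_n\otimes D(t\zeta_n)$. By (\ref{fock}) the phases are those required of a configuration. As the new vector take the normalization of $\varphi\otimes e_0+t\phi\otimes e_1$.

By (\ref{fock1}), the real part of the expectation of $V_n\otimes D(t\zeta_n)$ is
\[
1+t^2\Big(\ip\phi{c_n\phi}-\tfrac12|\zeta_n|^2-2\im\big(\zeta_n\ip\phi{s_n\varphi}\big)\Big)+O(t^4).
\]
The penalty contributes a further factor $e^{-\alpha t^2|\zeta_n|^2}$ to $x_n$. So (\ref{master}) gives
\[
\sum_nw_n\Big(-2\im\big(\zeta_n\ip\phi{s_n\varphi}\big)-(\tfrac12+\alpha)|\zeta_n|^2\Big)\le\ip\phi{L\phi}.
\]
The choice $\zeta_n=-i\,\overline{\ip\phi{s_n\varphi}}/(\frac12+\alpha)$ gives (\ref{Sineq}).

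\subsection{Proof of Proposition \ref{optimal}}\label{Poptimal}

Write $\delta=e^{-a^2/2}$. Divide the sphere of radius $a$ in $\C^k$ into cells of equal measure and of diameter at most $1/k$. Choose a point $z_n$ in each cell. The system $D(z_n)$ has vacuum expectations $\delta$, and it has the lift $\Theta^0_{nm}=-2\im\ip{z_n}{z_m}$.

Suppose that for every $k$ a proportion $c$ of the indices has a lift $\Theta$ with $\gamma(\Theta)\le w$. Apply Corollary \ref{integer} to $(\Theta-\Theta^0)/2\pi$. It gives a set $S$, of proportion bounded below, on which $\Theta=\Theta^0$.

Regard $\C^k$ as $\R^{2k}$, with complex structure $J$, and let $G$ be the average of $z_nz_n^{t}$ over $S$. By concentration of measure on the sphere, every quadratic form of operator norm at most one has the same average over $S$ as over the sphere, up to an error that tends to zero uniformly as $k\to\infty$. By duality, $G-a^2I/2k\to0$ in trace norm. Hence $G^{1/2}-aI/\sqrt{2k}\to0$ in Hilbert--Schmidt norm.

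The restriction of $\Theta^0/|S|$ to $S$ has the same non-zero singular values as $2G^{1/2}JG^{1/2}$. So its trace norm tends to $2a^2$. By (\ref{hadamard}) we get $w\ge2a^2$, that is, $e^{-w/4}\le\delta$.

\section{Proof of Theorem \ref{rigid}}\label{Prigid}

\subsection{Notation}

In this appendix $\theta_{nm}$ denotes the phases of the operators $V_n$, and $\tau_{nm}=|1-e^{i\theta_{nm}}|$. Thus $|\sin\theta_{nm}|\le\tau_{nm}$ and $1-\cos\theta_{nm}=\tau_{nm}^2/2$. Each $V_m$ is a multiple of a unitary operator, and
\begin{equation}\label{rotate}
\begin{aligned}
V_m^{-1}(1+c_n)V_m&=\cos\theta_{nm}\,(1+c_n)-\sin\theta_{nm}\,s_n,\\
V_m^{-1}s_nV_m&=\cos\theta_{nm}\,s_n+\sin\theta_{nm}\,(1+c_n).
\end{aligned}
\end{equation}

Let $l^2(w)$ be the space of functions on $S$ with norm $\|\zeta\|^2=\sum w_n|\zeta_n|^2$. Define operators from $l^2(w)$ to the Hilbert space by
\[
\cC\zeta=\sum_nw_n\zeta_nc_n\varphi,\qquad\cS\zeta=\sum_nw_n\zeta_ns_n\varphi .
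\]
The left-hand sides of (\ref{Cineq}) and (\ref{Sineq}) are $\|\cC^*\phi\|^2$ and $\|\cS^*\phi\|^2$.

If $\cC=\cS=0$, then $V_n\varphi=\varphi$ for all $n$, and so the $V_n$ commute. Assume this is not the case. The three inequalities are homogeneous in the weights, so we may rescale the weights to have
\[
\max(\|\cC\|,\|\cS\|)=1 .
\]
We shall reach a contradiction for large $\ell$. The constants in $O(\cdot)$ depend only on $K$. The symbol $o(1)$ denotes a quantity that tends to zero as $\ell\to\infty$, uniformly over all systems with the given $K$.

A kernel $F$ acts on $l^2(w)$ by $(F\zeta)_n=\sum_mw_mF_{nm}\zeta_m$. By Cauchy--Schwarz, the operator norm of an entrywise product satisfies
\begin{equation}\label{schur}
\|(F_{nm}G_{nm})\|^2\le\max_n\sum_mw_m|F_{nm}|^2\cdot\max_m\sum_nw_n|G_{nm}|^2 .
\end{equation}

\subsection{First estimates}

Insert $V_n=1+c_n+is_n$ into $\av{V_nV_m}=e^{i\theta_{nm}}\av{V_mV_n}$. This gives
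\begin{equation}\label{tau}
\tau_{nm}\le\sum_{\phi=V_m\varphi,\,V_m^*\varphi}\big(|\ip\phi{c_n\varphi}|+|\ip\phi{s_n\varphi}|\big).
\end{equation}
Since $\|\cC\|,\|\cS\|\le1$, it follows that
\begin{equation}\label{tau2}
\max_m\sum_nw_n\tau_{nm}^2=O(1).
\end{equation}
By (\ref{rotate}) and $L\varphi=0$,
\[
LV_m\varphi=V_m\sum_nw_n\big((1-\cos\theta_{nm})(1+c_n)+\sin\theta_{nm}\,s_n\big)\varphi .
\]
The same holds for $V_m^*$ with the opposite phases. Using (\ref{tau2}) we get
\begin{equation}\label{energy}
|LV_m\varphi|,\ |LV_m^*\varphi|,\ |Lc_m\varphi|,\ |Ls_m\varphi|=O(1).
\end{equation}

\subsection{The double commutator}

Let Greek indices run over $S\times\{\pm\}$. Put $V_{(n,+)}=V_n$, $V_{(n,-)}=V_n^*$ and $w_{(n,\pm)}=w_n$. Let $\bar\nu$ be $\nu$ with the opposite sign, and let $\theta_{\nu\mu}$ be the phases of the enlarged family. Then $L$ is a constant minus $\frac12\sum_\nu w_\nu V_\nu$.

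For fixed $\mu,\mu'$ consider the expression
\[
V_{\mu'}YV_\mu+e^{i\theta_{\mu'\mu}}V_\mu YV_{\mu'}-V_{\mu'}V_\mu Y-YV_{\mu'}V_\mu .
\]
It vanishes for $Y=1$. For $Y=V_\nu$ it equals $(1-e^{i\theta_{\nu\mu'}})(1-e^{-i\theta_{\nu\mu}})V_{\mu'}V_\nu V_\mu$. Take $Y=L$ and use $L\varphi=0$ to obtain
\[
\av{V_{\mu'}LV_\mu}+e^{i\theta_{\mu'\mu}}\av{V_\mu LV_{\mu'}}=-\frac12\sum_\nu w_\nu(1-e^{i\theta_{\nu\mu'}})(1-e^{-i\theta_{\nu\mu}})\av{V_{\mu'}V_\nu V_\mu}.
\]

Let $B=\sum w_\mu x_\mu V_\mu$, and write $B^*=\sum w_\mu y_\mu V_\mu$ with $y_\mu=\overline{x_{\bar\mu}}$. Put $B_\nu=B-V_\nu^{-1}BV_\nu$. Sum the last identity against $w_\mu w_{\mu'}x_\mu y_{\mu'}$. Since $\av{BLB^*}\ge0$, we get
\begin{equation}\label{double}
\av{B^*LB}\le\av{B^*LB}+\av{BLB^*}=E_1+E_2,
\end{equation}
where
\begin{align*}
E_1&=-\frac12\sum_\nu w_\nu\ip{B_{\bar\nu}\varphi}{V_\nu B_\nu\varphi},\\
E_2&=\sum_{\mu,\mu'}w_\mu w_{\mu'}x_\mu y_{\mu'}(1-e^{i\theta_{\mu'\mu}})\av{V_\mu LV_{\mu'}} .
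\end{align*}

\subsection{The real parts are negligible}

\begin{lemma}\label{smallC}
We have $\|\cC\|=o(1)$. In particular $\|\cS\|=1$ for large $\ell$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a unit eigenvector of $\cC^*\cC$ for its largest eigenvalue. Put $B=\sum w_m\zeta_m(1+c_m)$. Inequality (\ref{Cineq}) with $\phi=\cC\zeta$ gives
\[
\|\cC\|^4\le\frac2{\ell-1}\av{B^*LB}.
\]
So it is enough to show that $E_1$ and $E_2$ are $O(1)$.

By (\ref{rotate}),
\[
B_{(n,\pm)}\varphi=\sum_mw_m\zeta_m\big((1-\cos\theta_{nm})(1+c_m)\mp\sin\theta_{nm}\,s_m\big)\varphi .
\]
The kernel $1-\cos\theta_{nm}$ has norm $O(1)$, by (\ref{tau2}) and Schur's test. The terms containing $c_m$ and $s_m$ give a vector of squared norm $O(\sum_mw_m|\zeta_m|^2\tau_{nm}^2)$. By (\ref{tau2}) we get $\sum_\nu w_\nu|B_\nu\varphi|^2=O(1)$, and hence $E_1=O(1)$.

Next, $\av{V_\mu LV_{\mu'}}=\ip{(V_\mu^*-1)\varphi}{LV_{\mu'}\varphi}$. So (\ref{energy}) and $\|\cC\|,\|\cS\|\le1$ give $\sum_\mu w_\mu|\av{V_\mu LV_{\mu'}}|^2=O(1)$. Now (\ref{schur}) and (\ref{tau2}) give $E_2=O(1)$.
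\end{proof}

\subsection{The large phases are negligible}

For $F\subset S$ we write $w(F)=\sum_{n\in F}w_n$, and $\E_F$ for the weighted average over $F$.

\begin{lemma}\label{cell}
For every $\varepsilon>0$ there is $c(\varepsilon,K)>0$ such that every non-empty $H\subset S$ contains a set $F$ with
\[
w(F)\ge c(\varepsilon,K)\,w(H),\qquad\E_{F\times F}\,\tau_{nm}=O(\varepsilon).
\]
\end{lemma}

\begin{proof}
Put $f_n=V_n\varphi$, $g_n=V_n^*\varphi$ and $h_n=f_n\oplus g_n$, so that $|h_n|\le2K$. Start with $F=H$, and denote averages over $F$ by a bar.

Suppose that $\E_F|\re\ip y{h_n-\bar h}|>\varepsilon$ for some unit vector $y$. Split $F$ in two according to the sign of $\re\ip y{h_n-\bar h}$. Each part has relative weight at least $\varepsilon/8K$. The mean of $h_n$ on each part is at distance at least $\varepsilon/2$ from $\bar h$. So on one of the parts the squared norm of the mean exceeds $|\bar h|^2$ by at least $\varepsilon^2/4$. Replace $F$ by that part.

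This process stops after at most $16K^2/\varepsilon^2$ steps. For the final $F$,
\[
\E_{F\times F}\big|\ip{f_m}{f_n}-|\bar f|^2\big|+\E_{F\times F}\big|\ip{g_n}{g_m}-|\bar g|^2\big|=O(\varepsilon).
\]
The commutation relations give $\ip{f_m}{f_n}=e^{i\theta_{nm}}\ip{g_n}{g_m}$. Also $|\bar f|,|\bar g|\ge1$, since both vectors have inner product $1$ with $\varphi$. The lemma follows, because $|a-e^{i\theta}a'|\ge|1-e^{i\theta}|$ for real $a,a'\ge1$.
\end{proof}

\begin{lemma}\label{flat}
We have $\max_m\sum_nw_n\tau_{nm}^4=o(1)$.
\end{lemma}

\begin{proof}
Fix $0<\eta<1$. We claim that, for large $\ell$ and every unit vector $\phi$, the set
\[
H=\{n:\re\ip\phi{s_n\varphi}\ge\eta\}
\]
has weight less than $\eta$.

Suppose not. Take $F\subset H$ from Lemma \ref{cell}, with $\varepsilon$ small in terms of $\eta$ and $K$. Then $w(F)$ is bounded below independently of $\ell$. The operators $\bar c=\E_Fc_n$ and $\bar s=\E_Fs_n$ satisfy
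\[
|\bar s\varphi|\ge\eta,\qquad|\bar c\varphi|\le\|\cC\|\,w(F)^{-1/2}=o(1),\qquad\|[\bar c,\bar s]\|=O(\varepsilon).
\]

Let $t=1/(2K)$, and let $\varphi'$ be the normalization of $(1+t\bar s)\varphi$. Since $\|t\bar s\|\le\frac12$,
\[
\ip{\varphi'}{\bar s\varphi'}=\frac{2t\av{\bar s^2}+t^2\av{\bar s^3}}{1+t^2\av{\bar s^2}}\ge t\eta^2 .
\]
Commuting $\bar c$ past $\bar s$ gives $\ip{\varphi'}{\bar c\varphi'}=O(\varepsilon)+o(1)$. Hence
\[
\E_F|\ip{\varphi'}{V_n\varphi'}|\ge\sqrt{1+t^2\eta^4}-O(\varepsilon)-o(1)\ge1+\eta',
\]
where $\eta'>0$ depends only on $\eta$ and $K$. By Jensen's inequality the left-hand side of (\ref{M}) is at least $w(F)\eta'^2$. By (\ref{energy}) its right-hand side is $O(1/\ell)$. This is a contradiction for large $\ell$, and the claim follows.

Apply the claim to $\pm\phi$ and $\pm i\phi$. It shows that the set where $|\ip\phi{s_n\varphi}|\ge2\eta$ has weight at most $4\eta$. Since $\|\cS\|\le1$, we get $\sum w_n|\ip\phi{s_n\varphi}|^4=O(\eta)$. By Lemma \ref{smallC}, $\sum w_n|\ip\phi{c_n\varphi}|^4=o(1)$. As $\eta$ is arbitrary, the lemma follows from (\ref{tau}).
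\end{proof}

\subsection{The contradiction}

Let $\Sigma$ be the operator on $l^2(w)$ with kernel $\sin\theta_{nm}$.

\textbf{Step 1.} \emph{We have $\|\Sigma\|\le1+o(1)$.} The commutation relations give
\[
s_ns_m=\cos\theta_{nm}\,s_ms_n-i\sin\theta_{nm}\,(1+c_m)(1+c_n).
\]
Taking expectations,
\[
i\sin\theta_{nm}=\big(\av{s_ms_n}-\av{s_ns_m}\big)-(1-\cos\theta_{nm})\av{s_ms_n}-i\sin\theta_{nm}\av{c_mc_n}.
\]
The kernel $\av{s_ns_m}$ is that of $\cS^*\cS$, and $\av{s_ms_n}$ is its complex conjugate. Both operators lie between $0$ and $1$, so their difference has norm at most $1$.

The second kernel on the right has norm $o(1)$, by (\ref{schur}) and Lemma \ref{flat}. The third has norm $o(1)$, by (\ref{schur}), (\ref{tau2}) and Lemma \ref{smallC}.

\textbf{Step 2.} \emph{If $\|\zeta\|=1$ and $B=\sum w_m\zeta_ms_m$, then $\av{B^*LB}\le1+o(1)$.} By (\ref{rotate}),
\[
B_{(n,\pm)}\varphi=\pm(\Sigma\zeta)_n\,\varphi+r_{(n,\pm)},
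\]
where
\[
r_{(n,\pm)}=\sum_mw_m\zeta_m\big((1-\cos\theta_{nm})\,s_m\pm\sin\theta_{nm}\,c_m\big)\varphi .
\]
By (\ref{tau2}) and Lemmas \ref{smallC} and \ref{flat},
\[
\sum_\nu w_\nu|r_\nu|^2=O\Big(\max_m\sum_nw_n\big(\tau_{nm}^4+\|\cC\|^2\tau_{nm}^2\big)\Big)=o(1).
\]
Since $\av{V_\nu}=1$, it follows that $E_1=\|\Sigma\zeta\|^2+o(1)$.

Summing over the signs in $E_2$ gives
\[
E_2=\sum_{m,m'}w_mw_{m'}\zeta_m\overline{\zeta_{m'}}\Big((1-\cos\theta_{m'm})\av{s_mLs_{m'}}+i\sin\theta_{m'm}\av{c_mLc_{m'}}\Big).
\]
By (\ref{energy}), uniformly in $m'$,
\[
\sum_mw_m|\av{s_mLs_{m'}}|^2=O(1),\qquad\sum_mw_m|\av{c_mLc_{m'}}|^2=O(\|\cC\|^2).
\]
So $E_2=o(1)$, by (\ref{schur}), (\ref{tau2}) and the same two lemmas. The assertion now follows from (\ref{double}) and Step 1.

\textbf{Step 3.} \emph{Conclusion.} By Lemma \ref{smallC}, for large $\ell$ there is a unit vector $\zeta$ with $\cS^*\cS\zeta=\zeta$. Apply (\ref{Sineq}) to $\phi=\cS\zeta=B\varphi$. By Step 2,
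\[
1=\|\cS^*\phi\|^2\le(\tfrac12+\alpha)\av{B^*LB}\le\tfrac12+\alpha+o(1).
\]
Since $\alpha<\frac12$, this is impossible for large $\ell$. This completes the proof of Theorem \ref{rigid}.

\end{document}
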